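\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Kraus--Nehari theorem for opers\\ and Bers slices of higher rank}
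\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Schwarz lemma for the holomorphic Toda equations is used to estimate opers that send distinct points of the disc to opposite flags. For every complex simple group, the Schwarzian of such an oper has norm at most $6$, and only the Koebe function attains this value. The component of Anosov opers that contains the Fuchsian oper of a closed Riemann surface is shown to be bounded, and to obey Bers' length inequality with a constant independent of the group.
\end{abstract}

\section{Introduction}

Teichm\"uller space can be realised as a bounded domain because a univalent function $\psi$ on the unit disc $\dd$ cannot have a large Schwarzian derivative $S_\psi$. The precise statement is classical.

\begin{thm}[{\rm\cite{kraus,nehari}}]\label{KN}
If $\psi$ is meromorphic and univalent in $\dd$, then $(1-|z|^2)^2|S_\psi(z)|\le6$. Equality holds at some point if and only if $\psi$ is the Koebe function $z/(1-z)^2$, up to automorphisms of $\dd$ and of $\cc\pp^1$.
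\end{thm}

Let $X$ be a closed Riemann surface of genus at least $2$. The projective structures on $X$ with quasi-Fuchsian holonomy form an open set of quadratic differentials, whose component through the origin is the \emph{Bers slice}. It is bounded by Theorem~\ref{KN}. Bers \cite{bers} proved that throughout its closure the holonomy is discrete and faithful, and that translation lengths are at most twice those on $X$.

Now let $G$ be a simply connected complex simple Lie group, with flag manifold $G/B$. The part of locally univalent functions is played by the \emph{opers} of \cite{DS,BD}. These are holomorphic curves $\varphi$ in $G/B$ that are everywhere tangent to translates of the principal curve $\iota\colon\cc\pp^1\to G/B$. For $SL(n,\cc)$ they amount to linear differential equations of order $n$. An oper is described by holomorphic differentials $q_1,\dots,q_l$, where $l$ is the rank. The first is quadratic, and we call $S_\varphi=-2q_1$ the \emph{Schwarzian} of $\varphi$; the normalisation is such that $S_{\iota\circ\psi}=S_\psi$. Univalence has the following counterpart.

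\begin{defin}
An oper $\varphi$ is \emph{transverse} if the flags $\varphi(z)$ and $\varphi(w)$ are opposite whenever $z\ne w$.
\end{defin}

The part of quasi-Fuchsian groups is played by Anosov representations \cite{labourie,GW}. Given a non-empty subset $\Theta$ of the set $\Delta$ of simple roots, the opers on $X$ with $\Theta$-Anosov holonomy form an open set. We denote its component through the Fuchsian oper by $\cB_\Theta(X)$. Lema \cite{lema}, who calls the elements of $\cB_\Delta(X)$ \emph{quasi-Hitchin}, found an explicit neighbourhood of the origin inside this set, in analogy with the theorem of Ahlfors and Weill \cite{AW}. He asked whether quasi-Hitchin opers are transverse, and whether they extend continuously to the limit map. He established the extension near the Fuchsian oper, and for a class of $PGL(3,\cc)$-opers.

We have found in the literature no estimate of $\cB_\Delta(X)$ from the outside when $l>1$. The closest results are those of Lavie \cite{lavie69,lavie70}, who bounded the coefficients of equations of order $n$ that are \emph{disconjugate} in $\dd$, meaning that no non-trivial solution has $n$ zeros. Disconjugacy provides a univalent quotient of two solutions, to which Theorem~\ref{KN} applies. Transversality is strictly weaker (Example~\ref{cubic}), and a different argument is needed.\medbreak

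The main result of this paper, Theorem~\ref{main}, is that every transverse oper on $\dd$ satisfies
\[
(1-|z|^2)^2\,|S_\varphi(z)|\le6,
\]
whatever the group $G$. If equality holds at one point, then the higher differentials vanish identically and $\varphi$ comes from the Koebe function.

In section~\ref{minors}, we attach to an oper $l$ functions of two points that satisfy the Toda equations. Section~\ref{schwarz} contains the essential step, a version of Ahlfors' lemma \cite{ahlfors} for these equations. They are holomorphic, but become elliptic on totally real planes, and we choose the plane according to the phase of the solution. The main result is deduced in section~\ref{sharp}. Section~\ref{lengths} extends Bers' length inequality, with the constant $9/2$ for all groups. In section~\ref{compact}, we bound all the differentials $q_a$, assuming transversality for one simple root only.

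Closed surfaces are the subject of section~\ref{slices}. We answer the two questions of Lema just mentioned in the affirmative (Theorem~\ref{anosov}). It follows that every $\cB_\Theta(X)$ is a bounded domain, whose closure consists of opers with discrete and faithful holonomy (Theorem~\ref{slice}).

\section{Opers and their minors}\label{minors}

Write $B=TN$, with Lie algebras $\fb=\ft\oplus\fn$, and let $\fb_-,\fn_-$ be the opposite subalgebras. Fix Chevalley generators $e_j,f_j,h_j$ of $\fg$, with simple roots $\alpha_j$ and fundamental weights $\omega_j$, for $1\le j\le l$. Then
\[
\alpha_j=2\omega_j-\sum_{i\ne j}c_{ji}\,\omega_i,
\]
where the integer $c_{ji}$ is positive if $i,j$ are adjacent in the Dynkin diagram, and zero otherwise. Let $h=\sum r_jh_j$ be the sum of the positive coroots. The $r_j$ are positive integers, and the relation $\alpha_j(h)=2$ reads
\begin{equation}\label{r}
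2r_j-\sum_{i\ne j}c_{ji}r_i=2.
\end{equation}
Together with $e=\sum r_je_j$ and $f=\sum f_j$, the element $h$ defines the principal homomorphism $SL(2,\cc)\to G$, and the principal curve is given by $\iota(z)=\exp(zf)B$. Choose a basis $x_1=e,x_2,\dots,x_l$ of $\ker\ad e$ with $[h,x_a]=2m_ax_a$. Here $1=m_1<m_2\le\dots\le m_l$ are the exponents, and $m_l$ is the height of the highest root.

\begin{defin}
An \emph{oper} on a simply connected domain $\Omega\subseteq\cc$ is a map $\varphi\colon\Omega\to G/B$ that has a holomorphic lift $g\colon\Omega\to G$ with $g^{-1}g'\in f+\fb$.
\end{defin}

We recall the following facts from \cite{DS,BD,frenkel}. There is a lift, unique up to the centre of $G$, such that
\begin{equation}\label{normal}
g^{-1}g'=f+\sum_aq_a(z)\,x_a,
\end{equation}
and $g$ will always denote this lift. The holomorphic functions $q_a$ are arbitrary, and determine $\varphi$ up to left translation. If $\gamma$ is a conformal map, then $\varphi\circ\gamma$ is again an oper. If $\gamma$ is a M\"obius map, its coefficients are $(q_a\circ\gamma)(\gamma')^{m_a+1}$.

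The next lemma is also known (see \cite{frenkel,lema}); we include its short proof.

\begin{lem}\label{generic}
{\rm(i)} A Borel subalgebra that meets $f+\fb$ is opposite to $\fb$.

{\rm(ii)} Given an oper $\varphi$ and a flag $x$, the flag $\varphi(z)$ is opposite to $x$ for all $z$ outside a discrete set.
\end{lem}

\begin{proof}
(i) The set $f+\fb$ is $N$-invariant, so by the Bruhat decomposition we may assume that the subalgebra contains $\ft$. It then contains the root components of each of its elements, hence all the $f_j$, and so equals $\fb_-$.

(ii) Let $\fb_x$ be the Lie algebra of the stabiliser of $x$. This group has finitely many orbits on $G/B$, and their closures are algebraic. Outside a discrete set, $\varphi$ therefore takes values in a single orbit. Tangency to this orbit means that $\Ad(g^{-1})\fb_x$ meets $f+\fb$, and (i) applies.
\end{proof}

Let $V_j$ be the fundamental representation with highest weight vector $v_j$. Its lowest weight space is the eigenspace of $h$ with eigenvalue $-r_j$, and is spanned by $f^{r_j}v_j$. Let $\theta_j$ be the linear form that vanishes on the other weight spaces and has $\theta_j(f^{r_j}v_j)=r_j!$. Both $v_j$ and $\theta_j$ are $N$-invariant. A flag $x=pB$ determines a line and a hyperplane
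\[
L_j(x)=p\cdot\cc v_j,\qquad H_j(x)=p\cdot\ker\theta_j .
\]
By the Bruhat decomposition, two flags $x,y$ are opposite if and only if $L_j(x)\not\subset H_j(y)$ for every $j$.

\begin{defin}
The \emph{minors} of an oper are the functions
\[
\tau_j(z,w)=\theta_j\big(g(w)^{-1}g(z)v_j\big).
\]
The oper is \emph{$j$-transverse} if $\tau_j(z,w)\ne0$ whenever $z\ne w$.
\end{defin}

\noindent Thus an oper is transverse if and only if it is $j$-transverse for all $j$.

\begin{exa}\label{principal}
Suppose that $q_a=0$ for $a\ge2$. Then \eqref{normal} is solved in the principal $SL(2,\cc)$, where it becomes $u''=q_1u$. Up to translation, $\varphi=\iota\circ\psi$ with $S_\psi=-2q_1$. Since $v_j$ generates a copy of the $r_j$-th symmetric power of $\cc^2$,
\[
\tau_j(z,w)=\bigg(\frac{\psi(z)-\psi(w)}{\sqrt{\psi'(z)\psi'(w)}}\bigg)^{\!r_j}.
\]
Hence $\varphi$ is transverse if and only if $\psi$ is univalent. If $q_1=c^2$ is constant, the bracket equals $c^{-1}\sinh(c(z-w))$.
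\end{exa}

\begin{exa}\label{cubic}
The $SL(3,\cc)$-oper with $g^{-1}g'=f+8E_{13}$ corresponds to the equation $u'''=8u$. Setting $x=8(z-w)^3$, we have
\[
\tau_1(z,w)=(z-w)^2\sum_{n\ge0}\frac{x^n}{(3n+2)!}
=\frac{(z-w)^2}2\Big(1+\frac x{60}+\frac{x^2}{20160}+\cdots\Big).
\]
On $\dd\times\dd$ we have $|x|<64$. The quadratic formed by the three displayed terms has roots near $-78.2$ and $-257.8$, so its modulus exceeds $0.13$, whereas the other terms contribute less than $0.02$. Since $\tau_2(z,w)$ and $\tau_1(w,z)$ vanish together, the oper is transverse on $\dd$. The equation is not disconjugate there: the solution $\sum(2z)^{3n}/(3n)!$ is negative at $-1$, so it has a zero in $(-1,0)$, and two more by rotation.
\end{exa}

Near the diagonal, the minors of any oper agree with those of Example~\ref{principal} in their first terms.

\begin{prop}\label{expansion}
The function $\sigma_j=\tau_j/(z-w)^{r_j}$ is holomorphic on $\Omega\times\Omega$, and
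\[
\sigma_j(z,w)=1+\tfrac16r_j\,q_1(w)(z-w)^2+O(|z-w|^3),
\]
locally uniformly in $w$.
\end{prop}

\begin{proof}
Expand $g(w)^{-1}g(z)$ in iterated integrals of \eqref{normal}. A word of length $n$ in the letters $f,x_1,\dots,x_l$ has a coefficient that is $O(|z-w|^n)$. It contributes to $\tau_j$ only if it lowers the eigenvalue of $h$ by $2r_j$. If its letters other than $f$ are $x_{a_1},\dots,x_{a_p}$, this requires
\[
n=r_j+(m_{a_1}+1)+\dots+(m_{a_p}+1).
\]
Up to the stated error, we may therefore replace $q_1$ by the constant $q_1(w)$, and the other $q_a$ by zero. The result now follows from Example~\ref{principal}.
\end{proof}

Let $w_0\in G$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the principal homomorphism. It represents the longest element of the Weyl group, and satisfies $\theta_j(w_0v_j)=1$ and $\Ad(w_0^{-1})f=-e$. On the open set where $\varphi(z)$ and $\varphi(w)$ are opposite, there is a unique holomorphic factorisation
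\[
g(w)^{-1}g(z)=n_1w_0\,t\,n_2,\qquad n_1,n_2\in N,\quad t\in T,
\]
and $\tau_j=t^{\omega_j}$. On this set we define
\begin{equation}\label{Fk}
F=g(z)\,n_2^{-1}=g(w)\,n_1w_0\,t,\qquad
k_j=t^{-\alpha_j}=\tau_j^{-2}\prod_{i\ne j}\tau_i^{c_{ji}}.
\end{equation}
The computation that follows goes back to Leznov and Saveliev \cite{LS}.

\begin{prop}
We have
\begin{equation}\label{frame}
F^{-1}\partial_zF=f+t^{-1}\partial_zt,\qquad F^{-1}\partial_wF=-\sum_jr_jk_je_j.
\end{equation}
Moreover $\partial_z\partial_w\log\tau_j=r_jk_j$, so that the $k_j$ satisfy the Toda equations
\begin{equation}\label{toda}
\partial_z\partial_w\log k_j=-2r_jk_j+\sum_{i\ne j}c_{ji}r_ik_i.
\end{equation}
\end{prop}

\begin{proof}
The first expression for $F$ in \eqref{Fk} gives
\[
F^{-1}\partial_zF\in f+\fb,\qquad F^{-1}\partial_wF\in\fn,
\]
and the second gives
\[
F^{-1}\partial_zF\in t^{-1}\partial_zt+\fn_-,\qquad F^{-1}\partial_wF\in-\Ad(t^{-1})e+\fb_-.
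\]
Together these imply \eqref{frame}. The $\ft$-component of the Maurer--Cartan equation for $F$ is then $\partial_w(t^{-1}\partial_zt)=\sum r_jk_jh_j$. It remains to apply $\omega_j$ and $-\alpha_j$ to both sides.
\end{proof}

A change of lift multiplies $\tau_j$ by a function of $z$ and a function of $w$, which does not affect $\partial_z\partial_w\log\tau_j$. Hence {\it the form $k_j\,dz\,dw$ is independent of the conformal coordinate}. Finally, \eqref{r} and Proposition~\ref{expansion} give
\begin{equation}\label{diagonal}
(z-w)^2k_j(z,w)=\sigma_j^{-2}\prod_{i\ne j}\sigma_i^{c_{ji}}
=1+\tfrac16S_\varphi(w)(z-w)^2+O(|z-w|^3).
\end{equation}

\section{A Schwarz lemma in two variables}\label{schwarz}

In this section, $\varphi$ is a transverse oper on $\dd$, so that each $k_j$ is holomorphic and nowhere zero off the diagonal. By a \emph{hyperbolic density} we mean a smooth positive function $\lambda$ with $\partial_z\partial_{\bar z}\log\lambda=\lambda^2$. The basic example is the Poincar\'e density $\lambda_U=|\zeta'|/(1-|\zeta|^2)$ of a domain $U$ with Riemann map $\zeta\colon U\to\dd$.

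\begin{lem}\label{max}
Let $\lambda_1,\lambda_2$ be hyperbolic densities on disjoint open sets $U_1,U_2\subset\dd$. At any local maximum of the function
\[
\Phi(z,w)=\max_j\frac{|k_j(z,w)|}{\lambda_1(z)\lambda_2(w)}
\]
on $U_1\times U_2$, we have $\Phi\le1$. If $\Phi=1$ at such a point, then $k_1=\dots=k_l$ there.
\end{lem}

\begin{proof}
Let $(z_0,w_0)$ be a local maximum, and let $j$ be any index for which $|k_j(z_0,w_0)|$ is largest. Given a complex number $\varepsilon$ of modulus $1$, restrict $\log(|k_j|/\lambda_1\lambda_2)$ to the totally real plane
\[
z=z_0+\frac s{\lambda_1(z_0)},\qquad w=w_0+\frac{\varepsilon\bar s}{\lambda_2(w_0)},\qquad s\in\cc.
\]
The restriction has a local maximum at $s=0$. Applying $\partial_s\partial_{\bar s}$, we find
\[
\frac{\Re(\varepsilon\,\partial_z\partial_w\log k_j)}{\lambda_1\lambda_2}-2\le0
\]
at $(z_0,w_0)$. Since $\varepsilon$ is arbitrary, \eqref{toda} yields
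\[
\Phi\cdot\Big|\,2r_j-\sum_{i\ne j}c_{ji}r_i\frac{k_i}{k_j}\,\Big|\le2.
\]
By \eqref{r}, the number between the bars equals $2+\sum_{i\ne j}c_{ji}r_i(1-k_i/k_j)$. Its real part is at least $2$, because $|k_i/k_j|\le1$. Hence $\Phi\le1$.

If $\Phi=1$, then $k_i=k_j$ for all $i$ adjacent to $j$. The argument can be repeated with each such $i$ in place of $j$, and the Dynkin diagram is connected.
\end{proof}

\begin{thm}\label{lavrentiev}
If $U_1,U_2$ are disjoint simply connected subdomains of $\dd$, then
\[
|k_j(z,w)|\le\lambda_{U_1}(z)\,\lambda_{U_2}(w)
\]
for all $j$ and all $(z,w)\in U_1\times U_2$.
\end{thm}

\begin{proof}
Let $\zeta_1,\zeta_2$ be Riemann maps, and let $R<1$. Form $\Phi$ with the Poincar\'e densities of the relatively compact domains $\{|\zeta_1|<R\}$ and $\{|\zeta_2|<R\}$. It tends to zero at the boundary of their product, so it attains a maximum, which is at most $1$ by Lemma~\ref{max}. Now let $R\to1$.
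\end{proof}

Let $d$ be the distance on $\dd$ for the metric of curvature $-1$, and let
\[
\delta(z,w)=\tanh\tfrac12d(z,w)=\Big|\frac{z-w}{1-z\bar w}\Big|.
\]
The half-discs $U^\pm=\{z\in\dd:\pm\Im z>0\}$ have Poincar\'e densities
\begin{equation}\label{half}
\lambda_{U^\pm}(z)=\frac{\coth a(z)}{1-|z|^2},
\end{equation}
where $a(z)$ is the distance from $z$ to the real diameter.

\begin{cor}\label{goluzin}
For all $j$ and all distinct $z,w\in\dd$,
\[
|(z-w)^2k_j(z,w)|\le\frac1{1-\delta(z,w)^2}.
\]
\end{cor}

\begin{proof}
Both sides are unchanged if we reparametrise by an automorphism of $\dd$. We may thus assume that $z\in U^+$ and $w=\bar z$, so that $a(z)=a(w)=\frac12d(z,w)$. Theorem~\ref{lavrentiev} and \eqref{half} give
\begin{equation}\label{twopoint}
(1-|z|^2)(1-|w|^2)\,|k_j(z,w)|\le\delta(z,w)^{-2}.
\end{equation}
This is equivalent to the assertion, since $1-\delta^2=(1-|z|^2)(1-|w|^2)/|1-z\bar w|^2$.
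\end{proof}

\begin{rem}
For $G=SL(2,\cc)$ we have $k_1=\psi'(z)\psi'(w)/(\psi(z)-\psi(w))^2$. Theorem~\ref{lavrentiev} is then Lavrentiev's inequality for non-overlapping domains, and Corollary~\ref{goluzin} is one of Goluzin's distortion theorems; see \cite{goluzin}. For \emph{real} solutions of Toda systems, maximum principles that compare neighbouring nodes are familiar from the theory of cyclic Higgs bundles \cite{daili}.
\end{rem}

\section{The Schwarzian of a transverse oper}\label{sharp}

The sharp bound is obtained by letting the two points of Corollary~\ref{goluzin} coalesce. The case of equality takes more work, because it is a condition at the boundary of $U^+\times U^-$. We treat it with a barrier, in the manner of the boundary version of Ahlfors' lemma due to Bracci, Kraus and Roth \cite{BKR}.

\begin{thm}\label{main}
Let $\varphi\colon\dd\to G/B$ be a transverse oper. Then
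\[
(1-|z|^2)^2\,|S_\varphi(z)|\le6,\qquad z\in\dd.
\]
Equality holds at some point if and only if $\varphi(z)=\iota\big(z/(1-z)^2\big)$, up to an automorphism of $\dd$ and a translation by an element of $G$.
\end{thm}

\begin{proof}
By \eqref{diagonal} and Corollary~\ref{goluzin},
\[
\big|1+\tfrac16S_\varphi(0)z^2+O(|z|^3)\big|\le\frac1{1-|z|^2}.
\]
Letting $z\to0$ along a ray on which $S_\varphi(0)z^2\ge0$, we obtain $|S_\varphi(0)|\le6$. The inequality at other points follows by composing with automorphisms of $\dd$. The Koebe function gives equality, by Theorem~\ref{KN} and Example~\ref{principal}.

Suppose conversely that equality holds somewhere. We may arrange that $S_\varphi(0)=-6$. Form $\Phi$ on $U^+\times U^-$ with the densities \eqref{half}, so that $\Phi\le1$. As $y\to0^+$, formula \eqref{diagonal} gives
\begin{equation}\label{contact}
\Phi(iy,-iy)=\big(1+4y^2+O(y^3)\big)\Big(\frac{1-y^2}{1+y^2}\Big)^{\!2}=1+O(y^3).
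\end{equation}
We claim that $\Phi(z,\bar z)=1$ for every $z\in U^+$. Assume on the contrary that $\Phi(z_0,\bar z_0)<1$, and let $\zeta$ be a Riemann map of $U^+$ with $\zeta(z_0)=0$.

We first show that there exist $\epsilon,R_0\in(0,1)$ such that
\begin{equation}\label{gap}
\Phi(z,w)\le1-\epsilon\qquad\hbox{whenever $|\zeta(z)|\le R_0$ and $w\in U^-$.}
\end{equation}
Inequality \eqref{twopoint} holds for all pairs of distinct points, and implies that
\[
\Phi(z,w)\le\frac{\tanh a(z)\,\tanh a(w)}{\tanh^2\frac12d(z,w)}.
\]
Since $d(z,w)\ge a(z)+a(w)$ and $\log\tanh$ is strictly concave, the right-hand side is less than $1$ unless $w=\bar z$. Now let $z\to z_0$. If $w$ tends to a point of $(-1,1)$, the right-hand side tends to $0$. If $|w|\to1$, its upper limit is at most $\tanh a(z_0)<1$. Consequently, a sequence with $z_n\to z_0$ and $\Phi(z_n,w_n)\to1$ would have $w_n\to\bar z_0$, against our assumption. This proves \eqref{gap}.

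For $c>1$ and $R_0<R\le1$, the function
\[
\lambda_{c,R}=\frac{cR^c|\zeta|^{c-1}|\zeta'|}{R^{2c}-|\zeta|^{2c}}
\]
is a hyperbolic density on $\{0<|\zeta|<R\}$, being the pull-back of $\lambda_\dd$ by local branches of $(\zeta/R)^c$. It satisfies $\lambda_{c,R}\ge\lambda_{c,1}$ and
\[
\frac{\lambda_{c,1}}{\lambda_{U^+}}=\frac{c\sinh p}{\sinh cp},\qquad\hbox{where }p=-\log|\zeta|.
\]
Fix $c>1$ so close to $1$ that this ratio exceeds $1-\epsilon$ when $|\zeta|=R_0$. For $R<1$, consider the function of Lemma~\ref{max} formed with $\lambda_{c,R}$ on $\{R_0<|\zeta(z)|<R\}$, and with the Poincar\'e density of $\{w\in U^-:|\zeta(\bar w)|<R\}$. It extends continuously to the closure of the product. It is less than $1$ where $|\zeta(z)|=R_0$, by \eqref{gap}, and it vanishes on the rest of the boundary. By the lemma, it is at most $1$ everywhere. Letting $R\to1$, we conclude that
\[
\Phi(z,w)\le\frac{c\sinh p}{\sinh cp}=1-\tfrac16(c^2-1)p^2+O(p^4)\qquad\hbox{for }|\zeta(z)|>R_0.
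\]
By Schwarz reflection, $\zeta$ extends conformally across the real diameter, so $p(iy)/y$ has a positive limit as $y\to0^+$. This contradicts \eqref{contact}, and the claim is proved.

Each point $(z,\bar z)$ is thus a maximum of $\Phi$ with value $1$, and Lemma~\ref{max} shows that all the $k_j$ agree there. These points form a totally real surface, so the $k_j$ agree on $U^+\times U^-$. It follows that $\alpha_j(t^{-1}\partial_zt)=-\partial_z\log k_j$ is independent of $j$, which means that $t^{-1}\partial_zt=uh$ for a scalar function $u$. Fix $w\in U^-$. By \eqref{frame}, the lift $F\exp(ue)$ of $\varphi$ over $U^+$ has logarithmic derivative $f+(\partial_zu+u^2)e$. The uniqueness in \eqref{normal} shows that $q_a=0$ for $a\ge2$, on $U^+$ and hence on $\dd$. Example~\ref{principal} now reduces the statement to the case of equality in Theorem~\ref{KN}.
\end{proof}

\section{Translation lengths}\label{lengths}

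Corollary~\ref{goluzin} controls more than the Schwarzian, and we next use it to estimate the holonomy. For $M$ in $G$ or in the adjoint group, let $\Lambda(M)$ be the logarithm of the spectral radius of $\Ad M$. In rank one, this is the translation length in hyperbolic $3$-space. If $\gamma$ is a hyperbolic automorphism of $\dd$ with translation length $\ell$, then its image under the principal homomorphism has $\Lambda=m_l\ell$.

\begin{thm}\label{length}
Let $\varphi$ be a transverse oper on $\dd$, and let $\gamma$ be a hyperbolic automorphism of $\dd$ with translation length $\ell$. If $\varphi\circ\gamma=M\varphi$ with $M\in G$, then
\[
\Lambda(M)\le\tfrac92\,m_l\,\ell.
\]
\end{thm}

\begin{proof}
We pass to the strip $|\Im\zeta|<\pi/2$ by setting $z=\tanh\frac12\zeta$ and $w=\tanh\frac12\eta$, and we may assume that $\gamma$ becomes $\zeta\mapsto\zeta+\ell$. In this proof, $g,t,F,k_j$ refer to the oper in the new coordinate. By the invariance of $k_j\,d\zeta\,d\eta$,
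\begin{equation}\label{strip}
k_j(\zeta,\eta)=\frac{\exp E_j(z,w)}{4\sinh^2\frac12(\zeta-\eta)},
\end{equation}
where $E_j$ is the logarithm of the function \eqref{diagonal} of the original oper. It is holomorphic on $\dd\times\dd$ and vanishes to second order on the diagonal. By Corollary~\ref{goluzin}, $\Re E_j\le-\log(1-\delta^2)$.

Let $y=2\arctan\frac15$, so that $\sin2y=\frac{120}{169}$. We claim that, at every point $(x+iy,x-iy)$ with $x\in\rr$,
\begin{equation}\label{numbers}
|k_j|^{1/2}\le\tfrac{169}{120},\qquad
\big|\Re\,(\partial_\zeta-\partial_\eta)\log k_j\big|\le3.3.
\end{equation}
After translating the strip, we may take $x=0$. Then $\delta=\sin y$, and \eqref{strip} gives $|k_j|\le1/\sin^22y$, which is the first inequality. For the second, write $E(z)=E_j(z,-z)=\sum_{n\ge2}a_nz^n$. On $|z|=\frac35$ we have $\Re E\le2\log\frac{17}8$, so Carath\'eodory's inequality gives $|a_n|\le4\,(\frac53)^n\log\frac{17}8$. Hence
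\[
|E'(i/5)|\le\tfrac{20}3\log\tfrac{17}8\,\sum_{n\ge2}n\,3^{1-n}=\tfrac{25}3\log\tfrac{17}8<6.3.
\]
Differentiating $\log k_j(\zeta,-\zeta)$ at $\zeta=iy$, we obtain
\[
(\partial_\zeta-\partial_\eta)\log k_j=\tfrac{13}{25}E'(i/5)-2\coth iy.
\]
The last term is imaginary, and \eqref{numbers} follows.

Now regard $F$ and $t$ as functions of $x$, by evaluating them at $(x+iy,x-iy)$. After multiplying $M$ by a central element, we have $g(\zeta+\ell)=Mg(\zeta)$. Therefore $t$ has period $\ell$, and $F(x+\ell)=MF(x)$. Choose a smooth path $s(x)\in T$ with $s^2=t$; it stays in a compact set. By \eqref{frame}, the path $P=Fs^{-1}$ satisfies
\begin{equation}\label{path}
P^{-1}P'=\sum_jb_j(f_j-r_je_j)+Y,
\end{equation}
where $b_j=s^{-\alpha_j}$ and $Y=\frac12t^{-1}(\partial_\zeta-\partial_\eta)t$. Since $b_j^2=k_j$, the bounds \eqref{numbers} say that $|b_j|\le\frac{169}{120}$ and $|\Re\alpha_j(Y)|\le1.65$.

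Equip $\fg$ with the Hermitian product, invariant under a compact form of $G$, for which the adjoint of $\ad f_j$ is $\ad(r_je_j)$. The Hermitian part of $\ad Y$ has eigenvalues $0$ and $\Re\alpha(Y)$, where $\alpha$ runs over the roots, so its norm is at most $1.65\,m_l$. The sum in \eqref{path} contributes the Hermitian part
\[
\ad\sum_j(\Im b_j)\,i(f_j-r_je_j),
\]
whose norm is a convex function of the numbers $\Im b_j$. For any choice of signs, $\sum\pm i(f_j-r_je_j)$ is conjugate to $e+f$ under the compact part of $T$. The operator $\ad(e+f)$ is Hermitian and has the spectrum of $\ad h$, so its norm is $2m_l$. Altogether, the Hermitian part of $\ad(P^{-1}P')$ has norm at most
\[
\big(\tfrac{169}{60}+1.65\big)m_l<\tfrac92m_l.
\]
Thus $\|\Ad P(x)\|=O(e^{9m_lx/2})$ as $x\to\infty$, and the same holds for $F$. The theorem follows because $F(n\ell)=M^nF(0)$.
\end{proof}

\section{Transversality for a single root}\label{compact}

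Lemma~\ref{max} requires all the minors to be non-zero. If we give up explicit constants, one minor is enough to bound every differential. The proof is by Zalcman's rescaling method \cite{zalcman}, which reduces the question to opers with constant coefficients.

\begin{lem}\label{constant}
Let $A=f+\sum q_ax_a$, with constants $q_a$ that are not all zero. Then $\theta_j(e^{zA}v_j)$ is not a polynomial in $z$.
\end{lem}

\begin{proof}
Kostant \cite{kostant63,kostant78} proved that the invariant polynomials of $\fg$ separate the points of $f+\ker\ad e$, and that this set meets every $N$-orbit in $f+\fb$. It follows that $A$ is $N$-conjugate to $f+Y$ for each $Y\in\ft$ with the same invariants as $A$, and that these elements $Y$ form a non-zero orbit of the Weyl group. This group acts irreducibly, so we can choose $Y$ with $\omega_j(Y)\ne0$. As $v_j$ and $\theta_j$ are $N$-invariant, we may replace $A$ by $f+Y$.

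Let $z\to\infty$ along a ray on which $\Re(z\,\omega_j(Y))>0$, and on which distinct eigenvalues of $zA$ in $V_j$ have distinct real parts. The highest weight component of $e^{zA}v_j$ is $e^{z\omega_j(Y)}v_j$, so $\|e^{zA}v_j\|$ grows exponentially. By the Jordan normal form, the line spanned by $e^{zA}v_j$ converges to an eigenline $L$ of $A$. It lies in the closed orbit $L_j(G/B)$, so its stabiliser in $\fg$ is a parabolic subalgebra containing $A$. Some Borel subalgebra of this stabiliser contains $A$, and the corresponding flag $x$ has $L_j(x)=L$. By Lemma~\ref{generic}(i), $\theta_j$ does not vanish on $L$. Therefore $\theta_j(e^{zA}v_j)$ also grows exponentially.
\end{proof}

\begin{thm}\label{bounded}
There is a constant $C(G)$ such that every oper on $\dd$ that is $j$-transverse for some $j$ satisfies
\[
(1-|z|^2)\max_a|q_a(z)|^{1/(m_a+1)}\le C(G),\qquad z\in\dd.
\]
\end{thm}

\begin{proof}
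Denote the left-hand side by $\nu_\varphi(z)$; it is invariant under automorphisms of $\dd$. If the theorem fails, there are an index $j$ and $j$-transverse opers $\varphi_n$ with $\sup\nu_{\varphi_n}>n$. Replacing $\varphi_n(z)$ by $\varphi_n(R_nz)$, with $R_n<1$ close to $1$, we may assume that the supremum is attained. After an automorphism, it is attained at $0$. Call its value $\nu_n$.

The oper $\varphi_n(z/\nu_n)$ is $j$-transverse on $|z|<\nu_n$. Its coefficients satisfy
\[
\max_a|q_a(z)|^{1/(m_a+1)}\le\big(1-|z|^2/\nu_n^2\big)^{-1},
\]
with equality at $0$. By the theorems of Montel and Liouville, they converge locally uniformly, along a subsequence, to constants that are not all zero. The functions $\sigma_j(z,0)$ then converge to
\[
\sigma(z)=z^{-r_j}\theta_j(e^{zA}v_j),
\]
with $A$ as in Lemma~\ref{constant}. This is an entire function of exponential type, and $\sigma(z)=1+O(z^2)$ by Proposition~\ref{expansion}. It has no zeros, by Hurwitz's theorem. Hadamard's factorisation gives $\sigma\equiv1$, which contradicts the lemma.
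\end{proof}

\section{Bers slices}\label{slices}

Let $X=\dd/\Gamma$ be a closed Riemann surface. An oper on $X$ is an oper on $\dd$ whose coefficients are $\Gamma$-invariant differentials; we normalise it by $g(0)=1$. These opers form the vector space $\bigoplus_aH^0(X,K^{m_a+1})$, whose origin is the Fuchsian oper $\iota|_\dd$. Each of them satisfies $\varphi\circ\gamma=\rho(\gamma)\varphi$ for a unique homomorphism $\rho$ from $\Gamma$ to the adjoint group, its \emph{holonomy}. Both $\varphi$ and $\rho$ depend continuously on the coefficients.

A homomorphism is $\Theta$-Anosov if and only if it is $\alpha_j$-Anosov for each $\alpha_j\in\Theta$. We shall use only the following standard properties of an $\alpha_j$-Anosov homomorphism $\rho$, for which see \cite{GW,GGKW,KLP}.

\begin{enumerate}
\item There are continuous equivariant \emph{limit maps}
\[
\xi\colon\partial\dd\to L_j(G/B),\qquad \xi^*\colon\partial\dd\to H_j(G/B).
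\]
The holonomy of the Fuchsian oper is $\alpha_j$-Anosov, with $\xi=L_j\circ\iota$ and $\xi^*=H_j\circ\iota$.
\item The Anosov condition is open, and the limit maps depend continuously on $\rho$ in the uniform topology.
\item If $\gamma_n(0)\to p$ and $\gamma_n^{-1}(0)\to p'$, with $\gamma_n\in\Gamma$ and $p,p'\in\partial\dd$, then $\rho(\gamma_n)L\to\xi(p)$, uniformly on compact sets of lines $L\in L_j(G/B)$ that are not contained in $\xi^*(p')$.
\end{enumerate}

\begin{thm}\label{anosov}
Let $\varphi\in\cB_\Theta(X)$ and $\alpha_j\in\Theta$. Then $L_j\circ\varphi$ extends continuously to the closed disc, with boundary values $\xi$, and $\varphi$ is $j$-transverse. In particular, quasi-Hitchin opers are transverse.
\end{thm}

\begin{proof}
Consider the set of opers in $\cB_\Theta(X)$ for which
\begin{equation}\label{limit}
L_j(\varphi(z))\not\subset\xi^*(p)\quad\hbox{and}\quad\xi(p)\not\subset H_j(\varphi(z))
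\qquad\hbox{for all }z\in\dd,\ p\in\partial\dd.
\end{equation}
It contains the Fuchsian oper. It is open, by property 2 and the compactness of $(\dd\times\partial\dd)/\Gamma$. To see that it is closed in $\cB_\Theta(X)$, fix $p$. Each condition in \eqref{limit} says that a certain holomorphic function of $z$ has no zeros, and by property 2 this function can locally be chosen to depend continuously on the oper. It is never identically zero, by Lemma~\ref{generic}(ii), so Hurwitz's theorem applies. Since $\cB_\Theta(X)$ is connected, \eqref{limit} holds throughout.

Suppose that $z_n\to p\in\partial\dd$. Write $z_n=\gamma_n(y_n)$, with $y_n$ in a fixed compact set. Then $\gamma_n(0)\to p$, and every subsequence has a further subsequence along which $\gamma_n^{-1}(0)$ converges. By \eqref{limit} and property 3,
\[
L_j(\varphi(z_n))=\rho(\gamma_n)L_j(\varphi(y_n))\longrightarrow\xi(p).
\]
This proves the continuous extension.

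Let $Z\subset\dd\times\dd$ be the zero set of $\sigma_j$. It consists of the pairs with $z\ne w$ and $L_j(\varphi(z))\subset H_j(\varphi(w))$, so it is $\Gamma$-invariant. The distance $d(z,w)$ is bounded on $Z$. Otherwise, using the action of $\Gamma$, we would find $(z_n,w_n)\in Z$ with $w_n\to w\in\dd$ and $z_n\to p\in\partial\dd$. This would give $\xi(p)\subset H_j(\varphi(w))$, contrary to \eqref{limit}. Hence $Z/\Gamma$ is compact.

We finish with a plurisubharmonic function familiar from the study of disc bundles \cite{DO}. The Levi matrix of the $\Gamma$-invariant function $u=-\log(1-\delta^2)$ is
\[
\begin{pmatrix}(1-|z|^2)^{-2}&-(1-z\bar w)^{-2}\\[2pt]-(1-\bar zw)^{-2}&(1-|w|^2)^{-2}\end{pmatrix},
\]
which is positive definite when $z\ne w$. If $Z$ were not empty, it would be an analytic curve on which $u$ is strictly plurisubharmonic and attains a maximum. This is impossible.
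\end{proof}

All the estimates of the previous sections are now available on $X$.

\begin{thm}\label{slice}
Let $X$ be a closed Riemann surface of genus at least $2$.
\begin{enumerate}
\item For every non-empty $\Theta\subseteq\Delta$, the domain $\cB_\Theta(X)$ is bounded. The hyperbolic sup norms of the differentials are bounded in terms of $G$ alone, and every oper in the closure has discrete and faithful holonomy.
\item Every oper in the closure of $\cB_\Delta(X)$ satisfies
\[
\max_{z\in\dd}\,(1-|z|^2)^2|S_\varphi(z)|<6
\quad\hbox{and}\quad
\Lambda(\rho(\gamma))\le\tfrac92\,\Lambda(\rho_0(\gamma))\quad\hbox{for all }\gamma\in\Gamma,
\]
where $\rho_0$ is the holonomy of the Fuchsian oper.
\end{enumerate}
\end{thm}

\begin{proof}
1. The bounds follow from Theorems~\ref{anosov} and~\ref{bounded}. Let $\varphi$ lie in the closure, and let $\alpha_j\in\Theta$. Since $\sigma_j=1$ on the diagonal, Hurwitz's theorem shows that $\varphi$ is $j$-transverse.

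If $\rho$ is not discrete and faithful, there are elements $\gamma_n\ne1$ of $\Gamma$, not necessarily distinct, and lifts $M_n\in G$ of $\rho(\gamma_n)$ with $M_n\to1$. The functions $\theta_j(M_ng(z)v_j)$ converge to $\tau_j(z,0)$, so they have zeros $z_n\to0$. This means that $L_j(\varphi(\gamma_nz_n))\subset H_j(\varphi(0))$, whence $\gamma_nz_n=0$. That is impossible for large $n$, because $\Gamma$ acts freely and properly discontinuously.

2. The oper is transverse, by the argument just given, so Theorems~\ref{main} and~\ref{length} apply. The function $(1-|z|^2)^2|S_\varphi(z)|$ is $\Gamma$-invariant and attains its maximum. The Koebe function has Schwarzian $-6/(1-z^2)^2$, so a maximum equal to $6$ would be attained precisely on one geodesic. But no geodesic is $\Gamma$-invariant.
\end{proof}

In conclusion, the passage to higher rank leaves both the constant and the extremal function of Theorem~\ref{KN} unchanged. Our other estimates are not claimed to be optimal. The constant $C(G)$ comes from a compactness argument, and we do not know the sharp bounds for $q_2,\dots,q_l$. In Theorem~\ref{length}, the oper $\iota\big((1+z)^2/(1-z)^2\big)$ shows that $9/2$ cannot be replaced by any number less than Bers' value $2$; whether $2$ suffices for every group is left open.

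\end{document}
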